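\documentclass[11pt,a4paper]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal E}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Uniqueness of Magnetic Ginzburg--Landau Vortices\\ without a Symmetry Assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider finite-energy solutions of the magnetic Ginzburg--Landau equations in the plane, with no symmetry assumed. For all $\lambda\ge1$ and $n\ge1$, we show that a solution whose Higgs field vanishes to order $n$ at some point has at least the energy of the axisymmetric $n$-vortex, and that equality identifies it as that vortex. The proof combines a Pohozaev identity with a radial comparison profile adapted to the magnetic field of the solution. For large $\lambda$ we also prove uniqueness with no energy hypothesis: the $n$-vortex is the only solution of winding number $n$ with a single zero.
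\end{abstract}

\section{Introduction and main results}

For a Higgs field $\psi:\R^2\to\mathbb C$ and a vector potential $A:\R^2\to\R^2$, write
\[
\nabla_A:=\nabla-iA,\qquad B:=\operatorname{curl}A,\qquad W:=\tfrac12(1-|\psi|^2).
\]
The magnetic Ginzburg--Landau (or Abelian--Higgs) energy with coupling constant $\lambda>0$ is
\[
\E(\psi,A)=\frac12\int_{\R^2}\bigl\{|\nabla_A\psi|^2+B^2+\lambda W^2\bigr\}\dd x .
\]
By a \emph{solution} we mean a smooth pair of finite energy such that
\begin{equation}\label{GL}
-\Delta_A\psi=\lambda W\psi,\qquad \nabla B=\im(\bar\psi\nabla_A\psi)^\perp,
\end{equation}
where $(X_1,X_2)^\perp:=(-X_2,X_1)$. Translations, gauge transformations and the conjugation $(\psi,A)\mapsto(\bar\psi,-A)$ preserve solutions and their energy. We recall from \cite[Chapters II and III]{JT} that every solution has $|\psi|\le1$, that $W$, $|\nabla_A\psi|$ and $B$ decay exponentially, and that
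\begin{equation}\label{virial}
\int_{\R^2}B^2\dd x=\lambda\int_{\R^2}W^2\dd x .
\end{equation}
The winding number of a solution is the degree of $\psi/|\psi|$ on large circles.

An axisymmetric configuration of winding number $n\ge1$ has the form
\[
\psi=f(r)e^{in\theta},\qquad A=\frac{na(r)}r\,\mathbf e_\theta .
\]
We denote its energy by $2\pi E_\lambda(f,a)$. A \emph{radial solution} is a pair $(f,a)$ for which this configuration solves \eqref{GL} in $r>0$, with $(f,a)\to(0,0)$ as $r\downarrow0$ and $(f,a)\to(1,1)$ as $r\to\infty$. Berger and Chen \cite{BC} showed that a radial solution minimizes $E_\lambda$ in the class
\begin{equation}\label{class}
f\ge0,\qquad f',\ 1-f,\ a'/r\in L^2((0,\infty),r\dd r),\qquad a/r\in L^2((0,1),r\dd r).
\end{equation}
After partial results of Clemons \cite{Cl} and of Alama, Bronsard and Giorgi \cite{ABG}, Murakami \cite{Mu1} proved that the radial solution is unique for all $n\ge1$ and $\lambda>0$. Its first component is positive and is $O(r^n)$ at the origin. We call the corresponding configuration the \emph{$n$-vortex} and write $e_n=e_n(\lambda)$ for its energy. Thus
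\begin{equation}\label{radmin}
2\pi E_\lambda(f,a)\ge e_n\qquad\text{for all }(f,a)\text{ in the class \eqref{class}.}
\end{equation}

It is natural to ask what remains of this uniqueness when the symmetry is not imposed. At $\lambda=1$, Taubes \cite{T1,T2} showed that a solution is determined by its winding number and its zeros, counted with multiplicity. For $\lambda>1$ some hypothesis is needed, since Ting and Wei \cite{TW} constructed nonradial solutions. In winding number one, minimality is such a hypothesis. This was proved by Rivi\`ere \cite{Ri} for large $\lambda$, by Wei and Wu \cite{WW} near $\lambda=1$, and recently by Murakami \cite{Mu2} for all $\lambda>0$. For $n\ge2$ and $\lambda>1$, however, the $n$-vortex is unstable by Gustafson and Sigal \cite{GS}, so minimality cannot single it out.

Our first result characterizes the $n$-vortex, for every $n$, by its energy and the order of its zero.

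\begin{theoremA}[Sharp energy bound and uniqueness]\label{thmA}
Let $\lambda\ge1$ and $n\ge1$. Let $(\psi,A)$ be a solution, of any winding number, such that $|\psi(x)|=O(|x-x_0|^n)$ near some point $x_0$. Then
\[
\E(\psi,A)\ge e_n .
\]
Equality holds if and only if $(\psi,A)$ is the $n$-vortex up to translation, gauge transformation and conjugation.
\end{theoremA}

If a solution of winding number $n$ has only one zero, then that zero has order at least $n$ (Lemma~\ref{lem:order}), so Theorem~\ref{thmA} applies. For such solutions we can remove the condition on the energy when $\lambda$ is large.

\begin{theoremA}[Uniqueness with a single zero]\label{thmB}
For every $n\ge1$ there is $\lambda_n$ with the following property. If $\lambda\ge\lambda_n$, then every solution of winding number $n$ whose Higgs field vanishes at exactly one point is the $n$-vortex up to translation and gauge transformation.
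\end{theoremA}

\begin{remark}
The case $n=1$ of Theorem~\ref{thmA} is a sharp energy gap: for $\lambda\ge1$, every solution of positive energy, including those of winding number zero, has energy at least $e_1$. Indeed, if $\psi$ has no zero, then $\operatorname{div}(|\psi|^{-2}\nabla B)=B$ in $\R^2$. Hence $B=0$ by the maximum principle, $W=0$ by \eqref{virial}, and the energy vanishes.
\end{remark}

\begin{remark}
For $n\ge2$ and $\lambda>1$, the inequality in Theorem~\ref{thmA} is false for configurations that do not solve \eqref{GL}. By \cite{GS} there are configurations of winding number $n$ with energy below $e_n$, and a logarithmic cutoff makes $\psi$ vanish near a point at an arbitrarily small cost.
\end{remark}

\begin{remark}
We do not know whether Theorem~\ref{thmB} holds for all $\lambda>1$, and our proof gives no explicit value of $\lambda_n$. The range $\lambda<1$ is not treated here.
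\end{remark}

The closest earlier work is that of Mironescu \cite{Mi} on the equation without magnetic field, where a solution of degree $d$ with finite potential energy and a zero of order $|d|$ is shown to be radial. We take from it the idea of dividing by a radial profile and applying a Pohozaev identity to the quotient. The accompanying splitting of the energy is of the kind used by Lassoued and Mironescu \cite{LM}.

With a magnetic field, the Pohozaev identity acquires a Lorentz force term that has no sign. To handle it, we do not divide by the profile of the $n$-vortex. We divide by a profile built from the circular means of $B$ through a fixed-point problem (Proposition~\ref{prop:fixed}), and we use the solution of a Riccati equation as a multiplier. The required sign conditions follow from a differential inequality that holds whatever the magnetic field is (Lemma~\ref{lem:barrier}). The results of \cite{BC,Mu1} enter through \eqref{radmin} and in the final identification of the solution.

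Section~2 constructs the comparison profiles. Theorem~\ref{thmA} is proved in Section~3 and Theorem~\ref{thmB} in Section~4.

\section{Properties of comparison profiles}

Throughout, $t=\log r$, a dot denotes $\mathrm d/\mathrm dt$, and a prime denotes $\mathrm d/\mathrm dr$. Integrals in $t$ without limits are over $\R$. For a positive radial function $f$ we put
\[
w:=\tfrac12(1-f^2),\qquad \ell:=\dot f/f .
\]
Let $\mathcal Q$ be the set of nonincreasing, locally Lipschitz functions $Q:[0,\infty)\to[0,n^2]$ of the variable $r$ with $Q(0)=n^2$. Set
\[
f_*(r):=\Bigl(\frac{r^2}{r^2+8n^2/\lambda}\Bigr)^{n/2}.
\]

\begin{lemma}\label{lem:f}
For each $Q\in\mathcal Q$ there is a unique solution $f$ of
\begin{equation}\label{feq}
\ddot f=(Q-\lambda r^2w)f,\qquad f_*\le f\le1 .
\end{equation}
It depends continuously on $Q$ with respect to locally uniform convergence. Moreover, $\ell\ge0$, and for some $c>0$,
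\begin{align*}
f&=cr^n(1+O(r)),&\ell&=n+O(r)&&(r\downarrow0),\\
w&=O(r^{-2}),&\ell&\to0&&(r\to\infty).
\end{align*}
\end{lemma}

\begin{proof}
With $y:=8n^2/(\lambda r^2+8n^2)$ we have
\[
\ddot f_*/f_*=n^2y^2-2ny(1-y)\ge n^2-4n^2(1-y)\ge n^2-\tfrac\lambda2r^2(1-f_*^2).
\]
So $f_*$ is a subsolution and $1$ is a supersolution. Solving on an exhausting sequence of intervals gives $f$. As $t\to-\infty$, the coefficient in \eqref{feq} is $n^2+O(e^t)$ and $f$ is bounded and positive, which gives the expansion at the origin. At infinity, $f\ge f_*$ gives $w=O(r^{-2})$. Then $\ddot f$ is bounded and $f$ converges, so $\dot f\to0$.

If $f_1,f_2$ are two solutions, then $h:=f_1/f_2$ satisfies
\[
\frac{\mathrm d}{\mathrm dt}(f_2^2\dot h)=\frac\lambda2r^2f_2^4h(h^2-1).
\]
On a maximal interval where $h>1$, the function $f_2^2\dot h$ increases and has a nonnegative limit at the left endpoint. So $h$ increases there, although it tends to $1$ at the right endpoint. Hence $h\le1$, and $h=1$ by symmetry. Continuous dependence follows from uniqueness and compactness.

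For monotonicity we argue as in \cite[Lemma 2.1]{Mu1}. If $f$ decreased somewhere, it would have a local maximum at $r_1$ and a lower local minimum at some $r_2>r_1$. Then $\Delta f/f=Q/r^2-\lambda w$ would be nonpositive at $r_1$, nonnegative at $r_2$, and strictly smaller at $r_2$ than at $r_1$. This is impossible.
\end{proof}

\begin{lemma}\label{lem:m}
Let $f$ be $f_*$ or a solution of \eqref{feq}. There is a unique solution $m$ of
\begin{equation}\label{meq}
\dot m=r^2m^2-f^2,\qquad 0\le m\le1/r .
\end{equation}
It depends continuously on $f$, and it has a finite limit $m_0$ as $r\downarrow0$. If $m_*$ is the solution for $f_*$, then $m\ge m_*$, and $m_*$ has a positive lower bound on each interval $0<r\le R$. Finally,
\begin{equation}\label{value}
\int(\dot f^2+\lambda r^2w^2)\dd t+n^2m_0\ \ge\ e_n/\pi .
\end{equation}
\end{lemma}

\begin{proof}
Solve the equation backwards from the value $0$ at $t=t_1$. The solution stays between $0$ and $1/r$, and it increases with $t_1$ and with $f$. Letting $t_1\to\infty$ gives $m$ and the bound $m\ge m_*$. Also $m>0$, because $\dot m<0$ at any zero. The difference of two solutions has nondecreasing modulus and tends to zero as $r\to\infty$. This gives uniqueness, and hence continuous dependence. The behaviour near $r=0$ follows from $-f^2\le\dot m\le rm$.

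Put $\gamma:=n\exp(-\int_{-\infty}^tr^2m\dd t')$. Then
\[
-\frac{\mathrm d}{\mathrm dt}(m\gamma^2)=f^2\gamma^2+\frac{\dot\gamma^2}{r^2},
\]
and $m\gamma^2\to0$ at infinity. So the left side of \eqref{value} equals $2E_\lambda(f,1-\gamma/n)$. This pair belongs to the class \eqref{class}, and \eqref{radmin} applies.
\end{proof}

We now couple $Q$ to a given function $b$, which will be the mean magnetic field.

\begin{proposition}\label{prop:fixed}
Let $b$ be a continuous function of $r\in[0,\infty)$. There are $Q\in\mathcal Q$ and $T\in(-\infty,\infty]$ such that, with $f$ and $m$ given by \eqref{feq} and \eqref{meq},
\begin{equation}\label{Qeq}
Q>0\ \text{ and }\ \dot Q=-r^2\Bigl(mQ+\frac{b^2}m\Bigr)\quad\text{for }t<T,\qquad Q=0\quad\text{for }t\ge T .
\end{equation}
\end{proposition}

\begin{proof}
The set $\mathcal Q_b$ of $Q\in\mathcal Q$ with $|Q'|\le n^2+rb^2/m_*$ is convex, and it is compact for locally uniform convergence on $[0,\infty)$. Given $Q\in\mathcal Q_b$, form $f$ and $m$, and solve the linear problem
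\[
q'=-r(mq+b^2/m),\qquad q(0)=n^2 .
\]
The function $q$ decreases while it is positive, and once nonpositive it remains so. Since $rm\le1$ and $m\ge m_*$, we have $\max\{q,0\}\in\mathcal Q_b$. The map $Q\mapsto\max\{q,0\}$ is continuous by Lemmas~\ref{lem:f} and~\ref{lem:m}. The Schauder--Tychonoff theorem gives a fixed point.
\end{proof}

For the profile of Proposition~\ref{prop:fixed}, set
\[
s:=f^2,\quad \xi:=1-s,\quad \kappa:=r^2m,\quad p:=s/m,\quad \delta:=\kappa-p,\quad \chi:=\frac{r^2}{2+r^2}.
\]
From \eqref{meq} we obtain
\begin{equation}\label{kp}
\dot\kappa=\kappa(2+\delta),\quad \dot p=p(2\ell-\delta),\quad \kappa p=r^2s,\quad \kappa\le r,\quad p\ge rs,\quad \delta\le\kappa\xi .
\end{equation}
The next lemma is the only place where Theorem~\ref{thmA} uses $\lambda\ge1$.

\begin{lemma}\label{lem:barrier}
If $\lambda\ge1$, then $\ell\ge\chi\xi+\frac12\max\{\delta,0\}$. Consequently,
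\begin{equation}\label{sign}
(2p-\kappa+4\ell)K+(2p-\kappa+2\ell-2)\Sigma\ge0\qquad\text{whenever }0\le\Sigma\le r^2K .
\end{equation}
\end{lemma}

\begin{proof}
We have $\dot\ell=Q-\ell^2-\lambda r^2\xi/2$ and $\dot\xi=-2s\ell$. By \eqref{Qeq}, $\dot Q\le-\kappa Q\le0$. Differentiating the equation for $\ell$ and using these two bounds, we find
\begin{align}
\ddot\ell+2\ell\dot\ell+\lambda r^2(\xi-s\ell)&\le0,\label{N0}\\
\ddot\ell+(2\ell+\kappa)\dot\ell+\kappa\ell^2+\lambda r^2(\xi-s\ell+\tfrac12\kappa\xi)&\le0 .\label{N1}
\end{align}
The function $\ell$ is $C^1$. At $t=T$ we read $\ddot\ell$ as a right derivative, which suffices at a minimum point.

Put $\omega:=1-\chi$ and $u:=\chi s$. Then $r^2=2\chi/\omega$, $\dot\chi=2\chi\omega$ and $\ddot\chi=4\chi\omega(2\omega-1)$. Moreover,
\begin{equation}\label{chixi}
\zeta_0:=\frac{\mathrm d}{\mathrm dt}(\chi\xi)=\dot\chi\xi-2u\ell,\qquad
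\dot\zeta_0=\ddot\chi\xi-4\dot\chi s\ell-4u\ell^2-2u\dot\ell .
\end{equation}

\textbf{Step 1.} We show that $\ell\ge\chi\xi$. The function $\ell-\chi\xi$ tends to $n$ at the origin and to $0$ at infinity. Suppose that it has a negative minimum. At that point $0\le\ell<\chi\xi$, $\dot\ell=\zeta_0$ and $\ddot\ell\ge\dot\zeta_0$. Since $\xi-s\ell>0$, we may replace $\lambda$ by $1$ in \eqref{N0}. This gives $G(\ell)\le0$, where
\[
G(y):=\xi(\ddot\chi-2u\dot\chi+r^2)+(2\dot\chi\xi-4\dot\chi s+4u^2-r^2s)\,y-8uy^2 .
\]
Using $\chi\xi=1-\omega-u$ and $u\le1-\omega$, we compute
\begin{align*}
G(0)&=2\chi\xi\Bigl\{2\omega(2\omega-1-u)+\frac1\omega\Bigr\}\ge2\chi\xi\bigl\{2\omega(3\omega-2)+1\bigr\}>0,\\
G(\chi\xi)&=2\chi\xi\Bigl\{2(\omega-u)^2+\frac{(1-u)(1-4u\omega)}\omega\Bigr\}\ge0 .
\end{align*}
As $G$ is concave, $G(\ell)>0$, a contradiction. Note that the inequality $G(\chi\xi)\ge0$ holds at every point.

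\textbf{Step 2.} We show that $\ell\ge\chi\xi+\delta/2$. By \eqref{kp}, $\delta\le r\xi$, and $r\xi\to0$ at both ends. So, if the claim fails, $\ell-\chi\xi-\delta/2$ has a negative minimum. At that point Step~1 gives
\[
\ell=\chi\xi+d,\qquad 0\le d<\delta/2 .
\]
In particular $\delta>0$, so that $\kappa^2>r^2s$. By \eqref{kp},
\[
\zeta_1:=\tfrac12\dot\delta=\kappa+\tfrac12(\kappa^2-p^2)-\ell p,\qquad
\dot\zeta_1=(1+\kappa)\kappa(2+\delta)-p(p+\ell)(2\ell-\delta)-p\dot\ell .
\]
At the minimum, $\dot\ell=\zeta_0+\zeta_1$ and $\ddot\ell\ge\dot\zeta_0+\dot\zeta_1$. Since $\ell\le\xi+\kappa\xi/2$, we may replace $\lambda$ by $1$ in \eqref{N1}. Dropping $\kappa\ell^2$ and using \eqref{chixi}, we obtain $Z_1+Z_2+Z_3\le0$, where
\begin{align*}
Z_1&:=G(\ell)+\delta\zeta_0+\tfrac12r^2\kappa\xi,\\
Z_2&:=(2\ell+\delta-2u)\zeta_1,\\
Z_3&:=(1+\kappa)\kappa(2+\delta)-p(p+\ell)(2\ell-\delta).
\end{align*}

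To estimate $Z_1$, we use $G(\chi\xi)\ge0$ and $d<\delta/2$. They give
\begin{align*}
G(\ell)&\ge-d(4\dot\chi s+\kappa p)-8ud(2\chi\xi+d)\ge-\delta\bigl(2\dot\chi s+\tfrac12\kappa p+8u\chi\xi+2u\delta\bigr),\\
\delta\zeta_0&\ge-2u\delta\ell\ge-\delta(2u\chi\xi+u\delta).
\end{align*}
Since $(2+r^2)^2\ge8r$, we have $2\dot\chi s\le rs\le\kappa$. Since $\delta\le\kappa\xi$, $s\xi\le\frac14$ and $\chi^2\le r^2/8$, we have
\[
3u\delta\le\tfrac34\kappa,\qquad 10u\chi\xi\delta\le\tfrac52\chi^2\kappa\xi\le\tfrac12r^2\kappa\xi .
\]
Therefore $Z_1\ge-\delta(\frac74\kappa+\frac12\kappa p)$.

Next put $\nu:=\kappa-\chi\xi p$, so that $\nu\ge\delta$. Then
\[
\zeta_1=\nu+\tfrac12\delta\kappa+(\tfrac12\delta-d)p,\qquad\text{and hence}\qquad\delta\le\zeta_1\le\nu+\delta\kappa .
\]
As $u\le1$, it follows that $Z_2\ge\delta^2-2\nu-2\delta\kappa$. Finally, $2\ell-\delta\le2\chi\xi$ and $\ell\le1+\delta/2$ give
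\[
Z_3\ge(2+\delta)\nu+2(\kappa^2-p^2)+\delta\kappa^2\ge2\nu+\delta^2+2\delta(\kappa+p)+\delta\kappa^2 .
\]
Thus $Z_2+Z_3\ge\delta(2\kappa+\kappa^2)$. Since $p<\kappa$, we conclude that $Z_1+Z_2+Z_3>0$, a contradiction.

\textbf{Step 3.} We deduce \eqref{sign}. Denote its two coefficients by $k_1$ and $k_2$. Steps 1 and 2, together with $(1+r^2)p\ge2r^2s$, give
\begin{align*}
k_1+r^2k_2&=(1+r^2)(p-\delta)+(4+2r^2)\ell-2r^2\\
&\ge2r^2s+2r^2\xi-2r^2+(2+r^2)\max\{\delta,0\}-(1+r^2)\delta\ \ge\ 0 .
\end{align*}
Since $k_1\ge k_2$, we also have $k_1\ge0$. So \eqref{sign} holds for $\Sigma=0$ and for $\Sigma=r^2K$, and hence in between.
\end{proof}

\section{Proof of the energy bound}

Let $(\psi,A)$ be a solution with $|\psi|=O(r^n)$ at the origin. Write $D_t:=r\mathbf e_r\cdot\nabla_A$ and $D_\theta:=r\mathbf e_\theta\cdot\nabla_A$. Then $[D_t,D_\theta]=-ir^2B$, and \eqref{GL} becomes
\begin{equation}\label{cyl}
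(D_t^2+D_\theta^2)\psi+\lambda r^2W\psi=0,\quad
\partial_tB=-\im(\bar\psi D_\theta\psi),\quad \partial_\theta B=\im(\bar\psi D_t\psi).
\end{equation}
Let $\av{\cdot}$ denote the average over $\theta$, and put $b:=\av B$ and $\widetilde B:=B-b$. For $Q\in\mathcal Q$, let $f$ solve \eqref{feq} and set $v:=\psi/f$. Define
\begin{gather*}
K:=\av{|D_tv|^2},\qquad \Lambda:=\av{|D_\theta v|^2},\qquad N:=\av{|v|^2},\qquad J:=\av{\im(\bar vD_\theta v)},\\
\Pi:=\tfrac\lambda4r^2f^2\av{(1-|v|^2)^2},\qquad \Sigma:=\frac{r^2}{f^2}\av{\widetilde B^2},\\
H:=K-\Lambda+QN-\Pi+\Sigma,\qquad \Theta:=f^2(K+\Lambda-QN+\Pi+\Sigma).
\end{gather*}
Note that $\Theta=f^2(2K+2\Sigma-H)$.

\begin{lemma}\label{lem:id}
For every $Q\in\mathcal Q$, the following hold.
\begin{enumerate}
\item[\textup{(i)}] We have $\Sigma\le r^2K$. As $r\downarrow0$, $K=O(r^2)$ and $H=O(r)$.
\item[\textup{(ii)}] For almost every $t$,
\begin{equation}\label{poho}
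\dot H=-4\ell K-2(1+\ell)\Pi+2(1-\ell)\Sigma+\dot QN+2r^2bJ .
\end{equation}
\item[\textup{(iii)}] The energy satisfies
\begin{equation}\label{split}
\frac1\pi\E(\psi,A)=\int\bigl\{\dot f^2+\lambda r^2w^2+f^2Q+r^2b^2+\Theta\bigr\}\dd t .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\partial_\theta B=f\im(\bar\psi D_tv)$ and $|\psi|\le1$. Wirtinger's inequality gives $\av{\widetilde B^2}\le f^2K$, that is, $\Sigma\le r^2K$.

Choose a gauge with $A(0)=0$. Then $\Delta\psi=O(r^n)$, so the Taylor polynomial of $\psi$ of degree $n$ is homogeneous and harmonic. By Lemma~\ref{lem:f}, there are constants $c_\pm$, possibly zero, such that
\begin{equation}\label{origin}
v=v_0+O(r),\quad D_\theta v=\partial_\theta v_0+O(r),\quad D_tv=O(r),\quad v_0:=c_+e^{in\theta}+c_-e^{-in\theta}.
\end{equation}
Hence $K=O(r^2)$ and $\Lambda-n^2N=O(r)$, and so $H=O(r)$.

(ii) By \eqref{cyl} and \eqref{feq},
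\[
D_t^2v+2\ell D_tv+D_\theta^2v+Qv+\tfrac\lambda2r^2f^2(1-|v|^2)v=0 .
\]
Multiply by $2\overline{D_tv}$, take real parts and average. The commutation relation gives
\[
-2\re\av{\overline{D_tv}\,D_\theta^2v}=\dot\Lambda+2r^2\av{B\im(\bar vD_\theta v)} .
\]
We therefore obtain
\[
\frac{\mathrm d}{\mathrm dt}(K-\Lambda+QN-\Pi)=-4\ell K-2(1+\ell)\Pi+\dot QN+2r^2\av{B\im(\bar vD_\theta v)} .
\]
Since $\im(\bar vD_\theta v)=-f^{-2}\partial_tB$, the last term equals
\[
2r^2bJ-\frac{r^2}{f^2}\frac{\mathrm d}{\mathrm dt}\av{\widetilde B^2}=2r^2bJ-\dot\Sigma+2(1-\ell)\Sigma .
\]

(iii) Direct computation gives
\begin{align*}
\av{|D_t\psi|^2}&=f^2K+\dot f^2-f\ddot f(N-1)+\frac{\mathrm d}{\mathrm dt}\bigl[f\dot f(N-1)\bigr],\\
\lambda r^2\av{W^2}&=\lambda r^2w^2-\lambda r^2wf^2(N-1)+f^2\Pi .
\end{align*}
Add $\av{|D_\theta\psi|^2}=f^2\Lambda$ and $r^2\av{B^2}=r^2b^2+f^2\Sigma$, use \eqref{feq}, and integrate. The boundary terms vanish because $N$ is bounded and $\dot f\to0$ at both ends.
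\end{proof}

If the origin is the only zero of $\psi$, we also use the notation
\[
\alpha_t:=\frac{\im(\bar\psi D_t\psi)}{|\psi|^2},\qquad
\alpha_\theta:=\frac{\im(\bar\psi D_\theta\psi)}{|\psi|^2},\qquad
\beta:=\av{\alpha_\theta},\qquad\widetilde\alpha:=\alpha_\theta-\beta .
\]
When the winding number is $n$, we have
\begin{equation}\label{curl}
\partial_t\alpha_\theta-\partial_\theta\alpha_t=-r^2B,\qquad
\beta=n-\int_{-\infty}^tr^2b\dd t',\qquad\lim_{r\to\infty}\beta=0 .
\end{equation}

\begin{lemma}\label{lem:rec}
Suppose that the origin is the only zero of $\psi$ and that the winding number is $n$. If $|\psi|$ is radial and $\alpha_t=\widetilde\alpha=0$, then $(\psi,A)$ is gauge equivalent to the $n$-vortex.
\end{lemma}

\begin{proof}
Write $\psi=|\psi|e^{i(n\theta+\varphi)}$, with $\varphi$ single-valued on $\R^2\setminus\{0\}$. Then $A-\nabla\varphi=r^{-1}(n-\beta)\mathbf e_\theta$. Here $B=b$, so the right side is the smooth axisymmetric potential of $B$, and $\varphi$ extends smoothly across the origin. Thus $(|\psi|,1-\beta/n)$ is a radial solution, and the uniqueness theorem of \cite{Mu1} applies.
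\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
We may assume that $x_0=0$. Apply Proposition~\ref{prop:fixed} with $b=\av B$, and use the resulting $Q$, $f$, $m$ and $T$.

\textbf{Step 1.} We prove that
\begin{equation}\label{key}
\Theta-\frac{\mathrm d}{\mathrm dt}(mH)\ge2m\Pi\qquad\text{for }t<T .
\end{equation}
Since $J^2\le N\Lambda$, we have $2r^2bJ\le\kappa\Lambda+r^2b^2N/m$. By \eqref{Qeq} and the definition of $H$,
\[
\dot QN+2r^2bJ\le\kappa(\Lambda-QN)=\kappa(K-\Pi+\Sigma-H).
\]
Insert this in \eqref{poho}, and use $\dot m=\kappa m-f^2$ and $f^2=mp$. The left side of \eqref{key} is then at least
\[
m\bigl\{(2p-\kappa+4\ell)K+(2p-\kappa+2\ell-2)\Sigma+(\kappa+2+2\ell)\Pi\bigr\}.
\]
Now \eqref{key} follows from \eqref{sign} and Lemma~\ref{lem:id}(i).

\textbf{Step 2.} We show that $\int\Theta\dd t\ge0$, with equality only if $\Pi\equiv0$. Put
\[
I(t):=\int_{-\infty}^t\Theta\dd t',\qquad L(t):=\int_{-\infty}^t2m\Pi\dd t' .
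\]
As $mH\to0$ at the origin, \eqref{key} gives $I\ge mH+L$ for $t<T$. Therefore
\[
\dot I=\Theta\ge-f^2H\ge p(L-I)\qquad\text{for }t<T .
\]
The function $p$ is positive and integrable near $t=-\infty$, and $L$ is nonnegative and nondecreasing. Gronwall's inequality gives first $I\ge0$ on $(-\infty,T)$, and then
\[
I(t)\ge L(t_1)\Bigl(1-\exp\Bigl(-\int_{t_1}^tp\dd t'\Bigr)\Bigr)\qquad\text{for }t_1<t<T .
\]
Hence $\int_{-\infty}^T\Theta\dd t\ge0$, and the inequality is strict unless $\Pi=0$ on $(-\infty,T)$. For $t\ge T$ we have $Q=0$, so that $\Theta\ge f^2\Pi$. This proves the claim.

\textbf{Step 3.} By \eqref{meq} and \eqref{Qeq},
\[
f^2Q+r^2b^2=-\frac{\mathrm d}{\mathrm dt}(mQ)\qquad\text{for }t<T .
\]
Moreover, $mQ\to0$ as $t\to T$, whether or not $T$ is finite. So $\int(f^2Q+r^2b^2)\dd t\ge n^2m_0$. Combining this with \eqref{split}, \eqref{value} and Step~2, we obtain
\[
\E(\psi,A)\ge e_n+\pi\int\Theta\dd t\ge e_n .
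\]

\textbf{Step 4.} Suppose that $\E(\psi,A)=e_n$. Then $\Pi\equiv0$, that is, $|\psi|=f$. In \eqref{origin} we get $|v_0|\equiv1$, so exactly one of $c_\pm$ is nonzero. After a conjugation if necessary, the winding number is $n$. By \eqref{curl},
\[
\E(\psi,A)=2\pi E_\lambda(f,1-\beta/n)+\pi\int\av{f^2(\alpha_t^2+\widetilde\alpha^2)+r^2\widetilde B^2}\dd t .
\]
The pair $(f,1-\beta/n)$ lies in the class \eqref{class}, so \eqref{radmin} forces $\alpha_t=\widetilde\alpha=0$. By Lemma~\ref{lem:rec}, $(\psi,A)$ is the $n$-vortex up to gauge. The converse is clear.
\end{proof}

\section{Solutions with a single zero}

We begin with two facts that hold for every $\lambda>0$. The second is obtained by the level-set method of Talenti \cite{Ta}.

\begin{lemma}\label{lem:order}
Let $(\psi,A)$ be a solution of winding number $n\ge1$ whose only zero is the origin. Then $|\psi|=O(r^n)$, $B\ge0$, and
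\begin{equation}\label{talenti}
\lambda\int_{\R^2}W^2\dd x=\int_{\R^2}B^2\dd x\le\pi n^2 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\psi$ vanishes to finite order $k$. Its leading Taylor polynomial is harmonic, and after a constant gauge transformation we may assume that the real part of this polynomial is nonzero. Then $\re\psi$ has exactly $2k$ zeros on each small circle. Since $\psi$ winds $n$ times on that circle, $k\ge n$.

Away from the origin, the field $|\psi|^{-2}\im(\bar\psi\nabla_A\psi)=-|\psi|^{-2}(\nabla B)^\perp$ has curl $-B$. Its circulation around the boundary of a smooth bounded set $\Omega$ with $0\notin\partial\Omega$ is $2\pi n\mathbf 1_\Omega(0)-\int_\Omega B\dd x$. Take $\Omega=\{B<h\}$, where $h<0$ is a regular value different from $B(0)$. If $\Omega$ were nonempty, this number would be positive, whereas the circulation is negative. So $B\ge0$. In the same way, the sets $\{B>h\}$ with $h>B(0)$ are empty.

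For a regular value $h\in(0,B(0))$, let $\mu(h)$ be the area of $\{B>h\}$, and put $\Phi(h):=\int_{\{B>h\}}B\dd x$. Then
\[
\int_{\{B=h\}}|\nabla B|\le\int_{\{B=h\}}\frac{|\nabla B|}{|\psi|^2}=2\pi n-\Phi(h).
\]
The isoperimetric and Cauchy--Schwarz inequalities give $4\pi\mu\le(2\pi n-\Phi)(-\mu')$ for almost every $h$. Since $\Phi'=h\mu'$ almost everywhere,
\[
\int_{\R^2}B^2\dd x=\int_0^{B(0)}2h\mu\dd h\le\frac1{2\pi}\int_0^{B(0)}(2\pi n-\Phi)(-\Phi')\dd h\le\pi n^2 .
\]
The equality in \eqref{talenti} is \eqref{virial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Consider a sequence of solutions as in Lemma~\ref{lem:order}, with $n$ fixed and $\lambda\to\infty$. It suffices to show that, along a subsequence, they are eventually gauge equivalent to the $n$-vortex. We omit the index, and $C$ denotes constants independent of $\lambda$.

\textbf{Step 1.} We show that, along a subsequence,
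\begin{equation}\label{core}
\|B\|_{L^\infty}=o(\lambda),\qquad C^{-1}\le\frac{|\psi|}{\min\{1,(\sqrt\lambda\,r)^n\}}\le C .
\end{equation}
Put $\hat\psi(y):=\psi(y/\sqrt\lambda)$ and $\hat A(y):=\lambda^{-1/2}A(y/\sqrt\lambda)$. Then
\[
-\Delta_{\hat A}\hat\psi=\hat W\hat\psi,\qquad
\nabla\hat B=\lambda^{-1}\im(\overline{\hat\psi}\,\nabla_{\hat A}\hat\psi)^\perp,\qquad
\int_{\R^2}\hat W^2=\lambda\int_{\R^2}\hat B^2\le\pi n^2 .
\]
Since $|\hat\psi|\le1$, elliptic estimates in the Coulomb gauge on unit discs bound all covariant derivatives of $\hat\psi$ uniformly. They also show that $\hat B\to0$ in every $C^k(\R^2)$, which is the first assertion. In the gauge $y\cdot\hat A=0$, a subsequence of $\hat\psi$ converges in $C^\infty_{\rm loc}$ to a map $\Psi$ with bounded gradient. With $U:=\frac12(1-|\Psi|^2)\ge0$, it satisfies
\[
-\Delta\Psi=U\Psi,\qquad\int_{\R^2}U^2\le\pi n^2,\qquad|\Psi|=O(|y|^n).
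\]

We identify $|\Psi|$ by Mironescu's argument \cite{Mi}. In this paragraph $r=|y|$. Let $F$ solve \eqref{feq} with $\lambda=1$ and $Q\equiv n^2$, and form $w$, $\ell$, $\Pi$ and $H$ from $F$ and $\Psi/F$, with $A=0$ and $\lambda=1$. The proof of Lemma~\ref{lem:id}(i)--(ii) gives $H(-\infty)=0$ and $\dot H\le-2\Pi$. On the other hand, the usual Pohozaev identity reads
\[
\av{|\partial_t\Psi|^2-|\partial_\theta\Psi|^2-r^2U^2}=-\frac1\pi\int_{|y|<r}U^2 .
\]
Since $|\partial_t\Psi-\ell\Psi|^2\ge|\partial_t\Psi|^2+2\ell\,\partial_tU$ and $(U-w)^2\le U^2+w^2$, it follows that
\[
F^2H\ge n^2-\frac1\pi\int_{\R^2}U^2-2n^2\av U+2\ell\frac{\mathrm d}{\mathrm dt}\av U-r^2w^2 .
\]
The function $U$ is Lipschitz and square integrable, so it tends to zero at infinity. Hence the last three terms tend to zero along a sequence $t\to\infty$. As $H$ is nonpositive and nonincreasing, we conclude that $H\equiv0$, $|\Psi|=F$ and $\int U^2=\pi n^2$.

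In particular, no part of $\int\hat W^2$ escapes to infinity. By the gradient bound, there is $R$ such that $|\hat\psi|\ge\frac12$ on $\{|y|\ge R\}$ for all large $\lambda$. On $\{|y|\le R\}$, the maps $\hat\psi$ vanish to order $n$ and converge in $C^{n+1}$, so $|\hat\psi|/|y|^n\to F/|y|^n$ uniformly. This proves \eqref{core}.

\textbf{Step 2.} We apply Lemma~\ref{lem:id} with $Q:=\beta^2$. This function belongs to $\mathcal Q$ by \eqref{curl} and $b\ge0$. For large $\lambda$, \eqref{core} gives $n^2-Q\le\lambda r^2$, and therefore
\[
\frac{\mathrm d}{\mathrm dt}\bigl[r^nf(\ell-n)\bigr]=r^nf(Q-n^2-\lambda r^2w)\ge-2\lambda r^{n+2}f .
\]
Since $f$ is nondecreasing, integration gives $\ell\ge n-\lambda r^2$. Put $r_0=e^{t_0}:=(2\lambda)^{-1/2}$. For $r\le r_0$ we then have $\ell\ge\frac12$ and $f\le C(r/r_0)^n$. Together with $f_*\le f\le1$ and \eqref{core}, this yields
\[
C^{-1}\le|v|\le C\quad\text{for all }r,\qquad f\ge C^{-1}\quad\text{for }r\ge r_0/e .
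\]
Set $\eta:=|v|^2-1$ and $X:=J-\beta N=\av{\eta\widetilde\alpha}$. The last two terms of \eqref{poho} add up to $2r^2bX$.

For $r\le r_0$ and large $\lambda$, we have $\beta\ge n/2$ and $k:=r^2b/\beta\le\frac12$. Moreover,
\[
2\beta X\le\Lambda-\beta^2N=K-\Pi+\Sigma-H,\qquad\Sigma\le K/(2\lambda).
\]
Since $\dot\beta=-k\beta$, it follows that
\[
\beta\frac{\mathrm d}{\mathrm dt}\Bigl(\frac H\beta\Bigr)=\dot H+kH\le-(4\ell-k)K-2\Pi+(2+k)\Sigma\le-K-\Pi .
\]
Thus $H(t_0)\le-\frac12\int_{-\infty}^{t_0}(K+\Pi)\dd t$. At infinity, $H\to0$ by the decay of the solution and Lemma~\ref{lem:f}. Integrating \eqref{poho} over $(t_0,\infty)$, we arrive at
\begin{equation}\label{Mdef}
M:=\int_{-\infty}^{t_0}K\dd t+\int\Pi\dd t\ \le\ C\int_{t_0}^\infty r^2\bigl(\av{\widetilde B^2}+b|X|\bigr)\dd t .
\end{equation}
The number $M$ is finite. We shall show that the right side of \eqref{Mdef} is $o(1)M$.

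\textbf{Step 3.} Put $Y:=\av{|\psi|^2(\widetilde\alpha^2+\alpha_t^2)+r^2\widetilde B^2}$. We prove that
\begin{equation}\label{Ybound}
\int Y\dd t\le CM .
\end{equation}
By \eqref{cyl} and \eqref{curl},
\begin{equation}\label{maxwell}
\frac{\mathrm d}{\mathrm dt}\av{\widetilde B\widetilde\alpha}=-Y-f^2\beta X,\qquad
|f^2\beta X|\le\tfrac12Y+Cf^2\av{\eta^2}.
\end{equation}
The quantity $\av{\widetilde B\widetilde\alpha}$ tends to zero at both ends. So it suffices to bound $\int f^2\av{\eta^2}\dd t$ by $CM$.

For $t\ge t_0-1$ we have $f^2\av{\eta^2}=4\Pi/(\lambda r^2)\le C\Pi$. In particular, $\av{\eta^2}\le CM$ at some point of $[t_0-1,t_0]$. Since $|\partial_t\eta|\le C|D_tv|$, we obtain $\av{\eta^2}\le C(1+t_0-t)M$ for $t\le t_0$. In this range $f^2\le Ce^{2(t-t_0)}$, and \eqref{Ybound} follows.

\textbf{Step 4.} We estimate the term with $\widetilde B$ in \eqref{Mdef}. Wirtinger's inequality gives $\av{\widetilde B^2}\le Y$. By \eqref{Ybound}, the region $r\le\lambda^{-1/8}$ contributes at most $C\lambda^{-1/4}M$.

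Let $\phi$ equal $0$ for $r\le\lambda^{-1/4}$ and $1$ for $r\ge\lambda^{-1/8}$, and let it be affine in $t$ in between. Then $|\dot\phi|\le8/\log\lambda$. On the support of $\phi$ we have $|\av{\widetilde B\widetilde\alpha}|\le CY$ and $f^2\av{\eta^2}\le4\lambda^{-1/2}\Pi$. Multiplying \eqref{maxwell} by $\phi$ and integrating, we find
\[
\int\phi\,r^2\av{\widetilde B^2}\dd t\le\int\phi Y\dd t\le C\Bigl(\frac1{\log\lambda}+\frac1{\sqrt\lambda}\Bigr)M .
\]

\textbf{Step 5.} It remains to estimate the term with $X$. For $r\ge r_0$ we have $r|X|\le C(\Pi Y/\lambda)^{1/2}$. Hence, by \eqref{Ybound},
\[
\int_{t_0}^\infty r^2b|X|\dd t\le C\lambda^{-1/2}M\sup_{r>0}rb(r).
\]
For $r\le2r_0$, \eqref{core} gives $rb=o(\sqrt\lambda)$. For larger $r$, test $\operatorname{div}(|\psi|^{-2}\nabla B)=B$ with $(|x|-r_0)_+^2B$. By \eqref{talenti} and \eqref{core},
\[
\int_{|x|>2r_0}|x|^2|\nabla B|^2\dd x\le C\int_{\R^2}B^2\dd x\le C .
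\]
Therefore $r^2b(r)^2\le2\int_r^\infty\varrho^2b|b'|\dd\varrho\le C$ for $r\ge2r_0$, by the Cauchy--Schwarz inequality. So $\sup rb=o(\sqrt\lambda)$.

We have shown that $M\le o(1)M$. Thus $M=0$ for large $\lambda$, and then $Y\equiv0$ by \eqref{Ybound}. This means that $|\psi|=f$ and $\alpha_t=\widetilde\alpha=0$. Lemma~\ref{lem:rec} completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{JT} A. Jaffe and C. Taubes, \emph{Vortices and Monopoles}, Birkh\"auser, Boston, 1980.
\bibitem{BC} M. S. Berger and Y. Y. Chen, Symmetric vortices for the Ginzburg--Landau equations of superconductivity and the nonlinear desingularization phenomenon, \emph{J. Funct. Anal.} 82 (1989), 259--295.
\bibitem{Cl} C. B. Clemons, An existence and uniqueness result for symmetric vortices for the Ginzburg--Landau equations of superconductivity, \emph{J. Differential Equations} 157 (1999), 150--162.
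\bibitem{ABG} S. Alama, L. Bronsard and T. Giorgi, Uniqueness of symmetric vortex solutions in the Ginzburg--Landau model of superconductivity, \emph{J. Funct. Anal.} 167 (1999), 399--424.
\bibitem{Mu1} K. Murakami, Uniqueness of axisymmetric vortices in the magnetic Ginzburg--Landau equations, arXiv:2611.11360 (2026).
\bibitem{T1} C. H. Taubes, Arbitrary $N$-vortex solutions to the first order Ginzburg--Landau equations, \emph{Comm. Math. Phys.} 72 (1980), 277--292.
\bibitem{T2} C. H. Taubes, On the equivalence of the first and second order equations for gauge theories, \emph{Comm. Math. Phys.} 75 (1980), 207--227.
\bibitem{TW} F. Ting and J. Wei, Multi-vortex non-radial solutions to the magnetic Ginzburg--Landau equations, \emph{Comm. Math. Phys.} 317 (2013), 69--97.
\bibitem{Ri} T. Rivi\`ere, Towards Jaffe and Taubes conjectures in the strongly repulsive limit, \emph{Manuscripta Math.} 108 (2002), 217--273.
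\bibitem{WW} J. Wei and Y. Wu, Local uniqueness of the magnetic Ginzburg--Landau equation, \emph{J. Elliptic Parabol. Equ.} 6 (2020).
\bibitem{Mu2} K. Murakami, Uniqueness and axial symmetry of degree-one minimizers for the magnetic Ginzburg--Landau energy, arXiv:2612.37158 (2026).
\bibitem{GS} S. Gustafson and I. M. Sigal, The stability of magnetic vortices, \emph{Comm. Math. Phys.} 212 (2000), 257--275.
\bibitem{Mi} P. Mironescu, Les minimiseurs locaux pour l'\'equation de Ginzburg--Landau sont \`a sym\'etrie radiale, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 323 (1996), 593--598.
\bibitem{LM} L. Lassoued and P. Mironescu, Ginzburg--Landau type energy with discontinuous constraint, \emph{J. Anal. Math.} 77 (1999), 1--26.
\bibitem{Ta} G. Talenti, Elliptic equations and rearrangements, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 3 (1976), 697--718.
\end{thebibliography}
\end{document}
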